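\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{situation}[equation]{Situation}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
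\DeclareMathOperator{\rec}{rec}

\title[Bounding Serre's homothety constant]{Bounding Serre's homothety constant from one place of good reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the index of the homotheties in the $p$-adic Galois image of an abelian variety over a number field is bounded, for all $p$ at once, in terms of the dimension, the field, and one place of potentially good reduction. If the reduction is potentially good everywhere, then Serre's adelic homothety constant is bounded in terms of the dimension and the degree of the field alone. Polynomial bounds on torsion follow, uniformly in the abelian variety. The main local ingredient is a bound for the poles of the logarithm of a Breuil--Kisin Frobenius.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a number field and let $A$ be an abelian variety over $K$ of dimension $g\geq 1$. Write $\rho_p$ for the action of $G_K$ on the Tate module $T_pA$, and put $\rho=\prod_p\rho_p$. We study the scalars, or homotheties, in the images of these representations. Bogomolov \cite{Bog} proved that $\rho_p(G_K)$ contains an open subgroup of $\Z_p^\times$, and Serre made this uniform in $p$:

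\begin{theorem}[Serre, see {\cite[Th\'eor\`eme 3]{Win}}]
There is an integer $c(A)\geq 1$ such that $\rho(G_K)$ contains $x^{c(A)}$ for every $x\in\widehat{\Z}^\times$.
\end{theorem}

This constant controls Galois orbits of torsion points and enters quantitative forms of the Manin--Mumford theorem. The problem of bounding it is discussed by Galateau and Mart\'inez \cite{GM}. Can it be bounded independently of $A$?

Uniform results are known for elliptic curves \cite{Eck,Dav,LT}, for CM abelian varieties \cite{Eck}, within an isogeny class or a hybrid orbit \cite{Dil,RY}, and for fixed $p$ in a one-parameter family \cite{CT}. For general $A$, Zywina \cite{Zyw} bounds the $p$-adic index in terms of $g$, but only for $p$ beyond a threshold which grows with the Faltings height. At the remaining primes the classical method requires the index of the Galois image in the derived monodromy group, see \cite[Section 4]{GM}.

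A bound depending only on $g$ and $K$ would bound the torsion of $A(K)$, and so would prove the uniform boundedness conjecture. The usual hypothesis under which that torsion is known to be bounded is potentially good reduction at one given place. We show that the same hypothesis suffices for homotheties.

\begin{theorem}[see Theorem \ref{main}]\label{intro main}
Let $v$ be a finite place of $K$. There is an integer $c=c(g,K,v)\geq 1$ such that every $g$-dimensional abelian variety $A/K$ with potentially good reduction at $v$ satisfies:
\begin{enumerate}
\item for every prime $p$, the group $\rho_p(G_K)$ contains $x^c$ for all $x\in\Z_p^\times$;
\item the group $\rho(G_K)$ contains $x^{cb}$ for all $x\in\widehat\Z^\times$, where $b$ is the least common multiple of the numbers $p-1$, for $p$ lying under a place where $A$ does not have potentially good reduction.
\end{enumerate}
If $A$ has potentially good reduction at all places above a prime $q$, then $c$ can be taken to depend only on $g$, $[K:\Q]$ and $q$. In particular, if $A$ has potentially good reduction everywhere, then $c(A)$ is bounded in terms of $g$ and $[K:\Q]$.
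\end{theorem}

As a consequence (Corollary \ref{orbits}), the exponent of $A(L)_{\mathrm{tors}}$ is $O([L:K]^{1+\varepsilon})$ for finite extensions $L/K$, uniformly in $A$. The bounds obtained by reduction at $v$, as in \cite{CX}, are exponential in $[L:K]$. Our proof uses compactness, and gives no numerical value for $c$.

We do not bound the index in the derived group. Instead we find semisimple elements in the integral Lie algebra of inertia at $p$, and average their conjugates to a scalar. Section \ref{algebra} contains the construction of these elements for large $p$, and the averaging argument. Section \ref{facts} supplies such elements for a fixed $p$, and computes their traces using the place $v$. The theorem is proved in Section \ref{applications}.

\subsection*{Notations and Conventions}
Given $p$, let $k=\overline{\mathbb F}_p$, $W=W(k)$ and $C=\mathbb C_p$. We write $M_R=M\otimes_{\Z_p}R$. For a local field $F$, the inertia and wild inertia subgroups of $G_F$ are $I_F$ and $P_F$. The cyclotomic character has Hodge--Tate weight $1$, and the reciprocity map $\rec$ sends uniformizers to arithmetic Frobenius elements.

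Let $\fS=W[\![u]\!]$, let $\cO$ be the $p$-adic completion of $\fS[1/u]$, and let $\tO$ be the completed maximal unramified extension of $\cO$. These rings carry the Frobenius lift $\varphi$ with $\varphi(u)=u^p$. The absolute Galois group $G$ of $k(\!(u)\!)$ acts on $\tO$, commuting with $\varphi$, and the invariants are $\cO$. Fix compatible powers $u^r\in\tO$ for $r\in\Z_{(p)}$, and put $\omega_r(\gamma)=\gamma(u^r)/u^r$. Then $r\mapsto\omega_r$ identifies $\Z_{(p)}/\Z$ with the group of tame characters $G\to W^\times$.

\section{Some Lie algebra arguments}\label{algebra}

The first two subsections concern the following situation. In it, $\varphi$ and $G$ act on $\End(T)_{\tO}$ through the coefficients only.

\begin{situation}\label{local situation}
Let $n,e\geq1$, let $p>10n^2e$, and put $E=u^e-p$. Let $T$ be a free $\Z_p$-module of rank $n$ with a continuous action $\varrho\colon G\to\GL(T)$. A \emph{frame} is an element $Y\in\GL(T_{\tO})$ such that
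\begin{enumerate}
\item $\gamma(Y)=Y\varrho(\gamma)$ for all $\gamma\in G$; and
\item both $\Phi=\varphi(Y)Y^{-1}$ and $E\Phi^{-1}$ lie in $\End(T)_\fS$.
\end{enumerate}
We assume that a frame exists. If $Y$ is a frame and $B\in\GL(T_\fS)$, then $BY$ is a frame.
\end{situation}

We shall show that the tame part of $\varrho$ determines an element of the Lie algebra of the wild part.

\subsection{The tame part}

\begin{notation}
Let $P$ be the image of wild inertia. Choose a decomposition $\varrho(G)=P\rtimes S$, where $S$ is finite cyclic of order prime to $p$, and let $s\colon G\to S$ be the projection. Write $s=\sum_\omega\omega\,\epsilon_\omega$ with distinct tame characters $\omega$ and nonzero idempotents $\epsilon_\omega\in\End(T)_W$. Then $\varphi(\epsilon_\omega)=\epsilon_{\omega^p}$. Define $r(\omega)\in[0,1)$ by $\omega=\omega_{r(\omega)}$, and put
\[
D=\sum_\omega u^{r(\omega)}\epsilon_\omega,\qquad
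\theta=\sum_\omega\bigl(p\,r(\omega)-r(\omega^p)\bigr)\epsilon_{\omega^p}.
\]
The eigenvalues of $\theta$ are integers, and we have $\gamma(D)=Ds(\gamma)$ and $\varphi(D)=u^\theta D$.

Fix a composition series of the $G$-module $T/p$. Let $\fn\subset\End(T)$ consist of the endomorphisms whose reduction preserves this series and is zero on its graded pieces. Then $P\subset 1+\fn$ and $\fn^{n+1}\subset p\fn$.
\end{notation}

The first assertion of the next lemma is Raynaud's bound \cite{Ray}.

\begin{lemma}\label{tame}
We have $r(\omega)\leq e/(p-1)$ for all $\omega$, and the eigenvalues of $\theta$ lie in $[0,e]$. There is a frame with $YD^{-1}\in1+\fn_{\tO}$.
\end{lemma}

\begin{proof}
We work modulo $p$. A frame carries the composition series to a Galois invariant flag, which is therefore defined over $k(\!(u)\!)$. The group $\GL(T_{k[\![u]\!]})$ is transitive on such flags of a given type. So we may assume that $Y$ preserves the series. On a graded piece $V$ we obtain $Y_V$ and $\Phi_V$, where $\gamma(Y_V)=Y_Vs(\gamma)$, and $\Phi_V$ and $u^e\Phi_V^{-1}$ have entries in $k[\![u]\!]$.

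For $\omega$ occurring in $V$, the entries of $Y_V\epsilon_\omega$ lie in $u^{r(\omega)}k(\!(u)\!)$. Let $r'(\omega)$ be the least of their valuations. The identity $\varphi(Y_V\epsilon_\omega)=\Phi_VY_V\epsilon_{\omega^p}$ gives
\[
0\leq p\,r'(\omega)-r'(\omega^p)\leq e.
\]
Considering the least and the greatest value of $r'$, we get $0\leq r'\leq e/(p-1)<1$. Hence $r'=r$, and the first assertion follows.

It also follows that $B_V=Y_VD^{-1}$ has entries in $k[\![u]\!]$. We have $\varphi(B_V^{-1})=u^\theta B_V^{-1}\Phi_V^{-1}$. If $B_V^{-1}$ had a pole of order $a\geq1$, we would get $pa\leq a+e$, which is false. So $B_V$ is invertible over $k[\![u]\!]$. Now multiply $Y$ on the left by an element of $\GL(T_\fS)$ whose reduction preserves the series and induces $B_V^{-1}$ on each $V$.
\end{proof}

\begin{lemma}\label{grading}
Let $\fl\subset\End(T)$ be a $\Z_p$-submodule normalized by $S$. Then $D$ normalizes $\fl_{\tO}$, the element $u^\theta$ normalizes $\fl_\cO$, and $[\varphi^j(\theta),\fl_W]\subset\fl_W$ for all $j$.
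\end{lemma}

\begin{proof}
Since $2e<p-1$, Lemma \ref{tame} shows that $r(\omega)-r(\omega')$ depends only on $\omega/\omega'$. So $\Ad D$, $\Ad u^\theta$ and $\ad\varphi^j(\theta)$ act by scalars on each $S$-eigenspace of $\End(T)_W$. The module $\fl_W$ is the sum of its $S$-eigenspaces.
\end{proof}

\subsection{The wild part}

\begin{remark}\label{Lazard}
We recall some Lie theory. Let $R$ be one of $\Z_p,\fS,\cO,\tO$. The series $\exp$ and $\log$ are inverse bijections between $\fn_R$ and $1+\fn_R$. As $n^2<p$, the logarithm of a closed subgroup of $1+\fn$ is a $\Z_p$-Lie subalgebra of $\fn$, by \cite[Theorem B]{GSK}.

Let $\fl\subset\fn$ be a $\Z_p$-Lie subalgebra. By Engel's theorem $\fl/p$ is nilpotent, so brackets of length $j$ lie in $p^{\lfloor(j-1)/n^2\rfloor}\fl$. The degree $j$ part of the Campbell--Hausdorff series has denominator at most $p^{\lfloor(j-1)/(p-1)\rfloor}$, see \cite[Chapter II, \S8]{Bou}. Since $p-1\geq2n^2$, it follows that $\exp(\fl_R)$ is a group, and that $\log$ induces a homomorphism from it to $\bigl(\fl/(p\fl+[\fl,\fl])\bigr)_R$. This group acts on $\fl_R$ by operators which are unipotent modulo $p$.
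\end{remark}

The point of the next lemma is that the bound does not depend on $\fl$, however small $\fl$ is.

\begin{lemma}\label{poles}
Let $\fl\subset\fn$ be a $\Z_p$-Lie subalgebra normalized by $S$. Suppose that some frame has $\Phi=u^\theta\exp(X)$ with $X\in\fl_\cO$. Then
\begin{enumerate}
\item $p\theta\in\fl_W$; and
\item the image of $X$ in $(\fl/p)\otimes k(\!(u)\!)$ has a pole of order at most $5n^2e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\partial=u\frac{d}{du}$, $U=\exp(X)$, and
\[
\eta=\partial(U)U^{-1}=\sum_{j\geq0}\frac{(\ad X)^j}{(j+1)!}\,\partial X\in\fl_\cO .
\]
Then $\Omega=\partial(\Phi)\Phi^{-1}$ equals $\theta+u^\theta\eta u^{-\theta}$. By Lemma \ref{grading}, its expansion $\sum_i\Omega_iu^i$ has $\Omega_0\in\theta+\fl_W$ and $\Omega_{-e}\in\fl_W$. On the other hand $E\Omega\in u\End(T)_\fS$. Taking constant terms gives $\Omega_{-e}=p\Omega_0$, which proves (1).

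Let $\mathcal N=\Ad U-1$, acting on $\fl_\cO$. Inverting the formula for $\eta$ gives
\[
\partial X=\sum_{j\geq0}\frac{(-1)^j}{j+1}\,\mathcal N^j\eta .
\]
We have $\mathcal N^{n^2}\equiv0\pmod p$ and $v_p(j+1)\leq\lfloor j/(2n^2)\rfloor$. So the $j$-th term lies in $p^{\lfloor j/(2n^2)\rfloor}\fl_\cO$.

From $\eta=u^{-\theta}(\Omega-\theta)u^\theta$ and $U=u^{-\theta}\Phi$, we see that neither $u^eE\eta$ nor $u^eE\mathcal N$ involves negative powers of $u$. So the $j$-th term also lies in $(u^eE)^{-j-1}\fl_\fS$.

Modulo $p^m\fl_\cO$, only the terms with $j<2n^2m$ survive. Modulo $p^m$, the series $E^{-i}=u^{-ei}(1-pu^{-e})^{-i}$ has a pole of order at most $e(i+m)$. Therefore $\partial X$ modulo $p^m\fl_\cO$ has a pole of order at most $5n^2em$.

Suppose that the coefficient of $u^{-a}$ in $X$ is not in $p\fl_W$, where $a\geq1$. Taking $m=v_p(a)+1$, we get $a\leq5n^2e(v_p(a)+1)$. As $p>10n^2e$, this forces $v_p(a)=0$, and (2) follows.
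\end{proof}

We now shrink $\fl$ step by step. Describing $p$-extensions by Lie algebra valued series goes back to Abrashkin \cite{Abr}. Each step plays the growth under $\varphi$ against a bound coming from $E$, as is done for ideals of $\fS$ in \cite[Section 2]{GL}.

\begin{proposition}\label{wild}
In Situation \ref{local situation}, let $\fp=\log P$. Then $p\theta\in\fp_W$.
\end{proposition}

\begin{proof}
Fix $m\geq 1$ and put $\fp_m=\fp+p^m\fn$. It suffices to show that $p\theta\in(\fp_m)_W$. Consider the Lie algebras $\fl$ normalized by $S$, with $\fp_m\subset\fl\subset\fn$, for which there is a frame $Y=\exp(y)D$ with $y\in\fl_{\tO}$. By Lemma \ref{tame}, $\fn$ is one of them. Choose a minimal one. Then $\Phi=u^\theta\exp(X)$, where
\[
\exp(X)=\exp\bigl(u^{-\theta}\varphi(y)u^\theta\bigr)\exp(-y).
\]
The element $X$ lies in $\fl_{\tO}$ and is $G$-invariant, so $X\in\fl_\cO$. By Lemma \ref{poles}(1), it remains to prove that $\fl=\fp_m$.

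Put $\fl'=\fp_m+p\fl+[\fl,\fl]$ and $Q=\fl/\fl'$. Denote images in $Q_{\tO}=Q\otimes k(\!(u)\!)^{\mathrm{sep}}$ by a bar. For $\gamma\in G$ we have
\[
\exp(\gamma y)=\exp(y)\cdot D\,\varrho(\gamma)s(\gamma)^{-1}D^{-1}.
\]
As $\varrho(\gamma)s(\gamma)^{-1}\in P$, the second factor lies in $\exp(\fl'_{\tO})$. Hence $\bar y$ is $G$-invariant, that is, $\bar y\in Q\otimes k(\!(u)\!)$. Moreover
\[
\bar X=u^{-\ad\theta}\varphi(\bar y)-\bar y,
\]
and $\ad\theta$ has eigenvalues in $[-e,e]$. If $\bar y$ had a pole of order $a\geq1$, then $\bar X$ would have a pole of order at least $pa-e>5n^2e$. This contradicts Lemma \ref{poles}(2).

So $\bar y$ lifts to some $z\in\fl_\fS$. The frame $\exp(-z)Y$ has the form $\exp(y')D$ with $y'\in\fl'_{\tO}$, and minimality gives $\fl'=\fl$. A subalgebra of the nilpotent Lie algebra $\fl/p$ which surjects onto its abelianization is everything. Hence $\fl=\fp_m+p\fl$, and $\fl=\fp_m$ by Nakayama's lemma.
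\end{proof}

\subsection{Argument for scalars}

The next statement produces the identity matrix from conditions on traces over the residue field.

\begin{proposition}\label{scalars}
Given $n,d\geq1$, there is a number $p_1(n,d)$ with the following property. Let $R$ be the ring of a nontrivial valuation, of any rank, on an algebraically closed field. Assume that the residue field $\kappa$ has characteristic $0$ or greater than $p_1(n,d)$. Let $\Lambda\subset M_n(R)$ be a finitely generated submodule, normalized by a subgroup $\Gamma\subset\GL_n(R)$. Suppose that $\theta_1,\dots,\theta_d\in\Lambda$ and $\lambda\in\kappa^\times$ satisfy
\begin{enumerate}
\item $\prod_{j=0}^d(\theta_i-j)=0$ and $[\theta_i,\Lambda]\subset\Lambda$ for all $i$; and
\item $\sum_i\tr(\theta_i\mid V)=\lambda\dim V$ for every subspace $V\subset\kappa^n$ stable under $\Gamma$ and all the $\theta_i$.
\end{enumerate}
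Then $1\in\Lambda$.
\end{proposition}

\begin{proof}
We first prove the same assertion for $R=\mathbb C[\![t]\!]$. Fix $m\geq1$, and view $\GL_n(R/t^m)$ as a complex linear algebraic group. Let $\mathbf H$ be the smallest closed subgroup containing the images of $\Gamma$ and of the cocharacters $x\mapsto x^{\theta_i}$. By (1), it normalizes the image $\Lambda_m$ of $\Lambda$ in $M_n(R/t^m)$.

Let $\mathbf T$ be a maximal torus of $\mathbf H$ and let $\mathbf N$ be its normalizer. Each $\theta_i$ is $\mathbf H$-conjugate to some $\theta_i'\in\operatorname{Lie}\mathbf T$. The group $\mathbf N$ acts on $\operatorname{Lie}\mathbf T$ through a finite quotient. Let $z$ be the average of $\sum_i\theta_i'$ under this action, so that $z\in\Lambda_m\cap\operatorname{Lie}\mathbf T$.

Let $V$ be a composition factor of the $\mathbf H$-module $\mathbb C^n$. The unipotent radical acts trivially on $V$. Being invariant under the Weyl group, $z$ is central in the Lie algebra of the reductive quotient of $\mathbf H^\circ$. Since $\mathbf H=\mathbf H^\circ\mathbf N$, the action of $z$ on $V$ commutes with $\mathbf H$, so it is a scalar. By (2) its trace is $\lambda\dim V$, so the scalar is $\lambda$. Thus the semisimple operator $z$ has $\lambda$ as its only eigenvalue on $(R/t^m)^n$, and $z=\lambda$. We get $1\in\Lambda+t^mM_n(R)$ for all $m$, hence $1\in\Lambda$.

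In general, $\Lambda$ is generated by $n^2$ elements. The group $\Gamma$ may be replaced by the subgroup generated by $n^2$ of its elements whose reductions have the same linear span. So for fixed $n$ and $d$ the assertion is a first order sentence about valued fields. It holds for the field of complex Puiseux series, since each instance is defined over some $\mathbb C[\![t^{1/N}]\!]$. The theory of algebraically closed, nontrivially valued fields of residue characteristic $0$ is complete \cite{Rob}. Hence the sentence holds in residue characteristic $0$, and by the compactness theorem it holds in all large residue characteristics.
\end{proof}

\section{Some facts on Galois representations}\label{facts}

We first restate Proposition \ref{wild} for $p$-adic fields.

\begin{proposition}\label{large local}
Let $F/\Q_p$ be finite, with ramification index $e$ and residue field $\mathbb F_{p^f}\subset k$. Let $(T,\varrho)$ be a stable lattice of rank $n$ in a semistable representation of $G_F$ with Hodge--Tate weights in $\{0,1\}$. If $p>10n^2e$, then there are elements $\theta_0,\dots,\theta_{f-1}$ of the $W$-span of $\varrho(I_F)$ with the following properties.
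\begin{enumerate}
\item Each $\theta_j$ is diagonalizable with eigenvalues in $\{0,\dots,e\}$. We have $[\theta_j,\fl_W]\subset\fl_W$ for every $I_F$-stable submodule $\fl\subset\End(T)$.
\item Each $p\theta_j$ lies in the $W$-span of $\log\bigl(\varrho(P_F)\cap(1+p\End(T))\bigr)$.
\item Let $V$ be a $G_F$-subquotient of $T_k$. Let $h_j(V)\in\Z$ be the sum of the eigenvalues of $\theta_j$ on $V$, each taken in $\{0,\dots,e\}$. Then
\[
\det\bigl(\rec(x)^{-1}\mid V\bigr)=\prod_j\bar x^{\,p^jh_j(V)}\qquad\text{for }x\in\cO_F^\times.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The completed maximal unramified extension $\breve F$ has a uniformizer $\pi$ with $\pi^e=p$. The field of norms identifies $G$ with the absolute Galois group of $\breve F(\pi^{1/p^\infty})$. This subgroup of $I_F$ surjects onto $I_F/P_F$, its wild inertia lies in $P_F$, and $\omega_r$ becomes the character of $\pi^r$.

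By Kisin \cite[1.3.15, 2.1.5, 2.1.15]{Kis}, we have $T|_G\cong\operatorname{Hom}_{\fS,\varphi}(\mathfrak M,\tO)$ for a free $\fS$-module $\mathfrak M$ of rank $n$ with a Frobenius whose linearization has cokernel killed by $E$. Evaluating a basis of $T$ on a basis of $\mathfrak M$ gives a frame. So we are in Situation \ref{local situation}, and we put $\theta_j=\varphi^j(\theta)$.

Part (1) follows from Lemmas \ref{tame} and \ref{grading}. Since $\fp_W$ is stable under $\varphi$, Proposition \ref{wild} gives $p\theta_j\in\fp_W\cap p\End(T)_W=(\fp\cap p\End(T))_W$. This proves (2).

For (3), put $r_j=\sum_\omega r(\omega^{p^{-j}})$, summed with multiplicity over the tame characters occurring in $V$. Then $h_j(V)=pr_{j+1}-r_j$. As $V$ is a representation of $G_F$, these characters are permuted by $\omega\mapsto\omega^{p^f}$, so $r_f=r_0$. Hence $\sum_jp^jh_j(V)=(p^f-1)r_0$. Now $\det V$ restricts to $\omega_{r_0}$ on inertia, and $\omega_{1/(p^f-1)}(\rec(x))$ reduces to $\bar x^{-1}$ by \cite[\S1.5]{Ser72}.
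\end{proof}

For a fixed prime we use Sen operators instead.

\begin{remark}\label{Sen recall}
Let $F/\Q_p$ be finite, and let $(T,\varrho)$ be a continuous representation of $I_F$ on a finite free $\Z_p$-module. Its Sen operator $\Theta\in\End(T)_C$ is compatible with tensor products, subquotients and finite extensions of $F$, and it lies in $\operatorname{Lie}(\varrho(I_F))\otimes C$, see \cite{Sen}. It is idempotent for the Tate module of an abelian variety.

There are positive integers $a=a(p)$ and $c(F)$, \emph{independent of $T$ and of its rank}, such that
\begin{equation}\label{Sen bound}
\varrho\equiv1\pmod{p^a}\quad\Longrightarrow\quad p^{c(F)}\Theta\in\End(T)_{\cO_C}.
\end{equation}
This is Tate--Sen descent \cite[Proposition 3.2.6 and \S4.1]{BC08}, applied over $\breve F$. It rests on the estimates of \cite[\S3]{Tat}, which hold for any perfect residue field. In detail, for some $m$ depending only on $F$, descent gives a basis of $T_{\cO_C}$ fixed by the kernel of the cyclotomic character $\chi$. In this basis a generator $\gamma$ of $\Gal(\breve F(\mu_{p^\infty})/\breve F(\mu_{p^m}))$ acts by a matrix $U$ over $\breve F(\mu_{p^m})$ with $v_p(U-1)>1/(p-1)$, and $\Theta=\log U/\log\chi(\gamma)$.
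\end{remark}

In part (2) below we apply \eqref{Sen bound} to functions on the Galois image. The relation between $\Theta$ and such functions is familiar from \cite{BC16}.

\begin{proposition}\label{Sen}
Let $\varrho,\varrho'\colon I_F\to1+p^aM_n(\Z_p)$ be continuous representations, with Sen operators $\Theta$ and $\Theta'$.
\begin{enumerate}
\item If $\varrho\equiv\varrho'\pmod{p^{m+a}}$, then $\Theta-\Theta'\in p^{m-c(F)}M_n(\cO_C)$.
\item Let $\fh\subset p^2M_n(\Z_p)$ be a submodule with $[\fh,\fh]\subset p^2\fh$. If $\varrho(I_F)\subset\exp(p^a\fh)$, then $p^{c(F)}\Theta\in\fh_{\cO_C}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), apply \eqref{Sen bound} to the lattice $\{(x,y):x\equiv y\bmod p^m\}$ in $\varrho\oplus\varrho'$.

For (2), choose a basis $e_1,\dots,e_r$ of $\fh$. It gives coordinates $x_1,\dots,x_r$ on the group $\exp(\fh)$, in which the group law is given by restricted power series over $\Z_p$. So this group acts by right translation on $\mathcal T=\Z_p\langle x_1,\dots,x_r\rangle$, and $\exp(p^a\fh)$ acts trivially on $\mathcal T/p^a$.

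Let $\mathcal P_m\subset\mathcal T[1/p]$ be the image of the space of polynomials of degree at most $m$ on $M_n(\Q_p)$, and put $T_m=\mathcal P_m\cap\mathcal T$. This is a stable lattice in $\mathcal P_m$. It is saturated in $\mathcal T$, so $I_F$ acts trivially on $T_m/p^a$. The logarithm series of $\exp(\sum x_ie_i)$ converges in $M_n(\mathcal T)$. Hence for some $m$ there are $f_1,\dots,f_r\in T_m$ with $f_i\equiv x_i\pmod{p\mathcal T}$.

Write $\Theta=\sum_jt_je_j$ with $t_j\in C$. By compatibility with tensor products and quotients, the Sen operator of $T_m$ is the left invariant derivation defined by $\Theta$. Apply \eqref{Sen bound} to $f_i\in T_m$ and evaluate at the origin. We get
\[
p^{c(F)}\sum_jt_j\frac{\partial f_i}{\partial x_j}(0)\in\cO_C\qquad\text{for all }i.
\]
The Jacobian matrix is the identity modulo $p$, so $p^{c(F)}t_j\in\cO_C$ for all $j$.
\end{proof}

The remainder of this section verifies the trace condition of Proposition \ref{scalars}.

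\begin{situation}\label{global situation}
Fix $g$, $K$ and $v$, and put $n=2g$. Let $\mathcal A$ be the collection of $g$-dimensional abelian varieties over $K$ with potentially good reduction at $v$. For $A\in\mathcal A$ put $K_A=K(A[15],\sqrt{-1})$. This is a totally imaginary Galois extension of $K$, of degree dividing $M=2\,|\GL_n(\Z/15)|$. By Raynaud's criterion \cite[Expos\'e IX, 4.7]{SGA}, $A$ is semistable over $K_A$. It therefore has good reduction at the places of $K_A$ above $v$.
\end{situation}

Let $L\supset K_A$ be a number field and let $p>10n^2[L:\Q]$. For each place $w\mid p$ of $L$, Proposition \ref{large local} applied to $T_pA$ gives elements $\theta_{w,j}$ and integers $h_{w,j}(V)$. The next lemma is a variant of the isogeny character argument of \cite{Ser72,Dav,LV}.

\begin{lemma}\label{weight large}
Given $d$, there is a number $p_2=p_2(d,g,K,v)$ with the following property. Let $A\in\mathcal A$, let $L\supset K_A$ satisfy $[L:\Q]\leq d$, and let $p>p_2$. Then every $G_L$-subquotient $V$ of $A[p]\otimes k$ satisfies
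\[
\sum_{w\mid p}\sum_jh_{w,j}(V)=\tfrac12[L:\Q]\dim V.
\]
\end{lemma}

\begin{proof}
Denote the left side by $h$, so that $0\leq h\leq nd$. Fix a generator $\alpha\in\cO_K$ of a positive power of $v$. We may assume $v\nmid p$. By semistability, the character $\delta=\det V$ is unramified outside $p$. The reciprocity law for $\alpha\in L^\times$ therefore reads
\[
\prod_{w\mid p}\prod_j(\alpha\bmod w)^{p^jh_{w,j}(V)}=\prod_{w\mid v}\delta(\mathrm{Frob}_w)^{\operatorname{ord}_w(\alpha)}.
\]
Fix a homomorphism from the ring of algebraic integers to $k$. The left side is the image of a product $\beta$ of $h$ conjugates of $\alpha$. Each $\delta(\mathrm{Frob}_w)$ is the image of a product of $\dim V$ Frobenius eigenvalues of the reduction of $A$ at $w$. So the right side is the image of a product $\beta'$ of Weil numbers, and all conjugates of $\beta'$ have absolute value $|N_{L/\Q}\alpha|^{\dim V/2}$.

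Both $\beta$ and $\beta'$ lie in a finite set depending only on $d$, $g$, $K$ and $\alpha$. Hence $\beta=\beta'$ for large $p$. Put $\mu=|N_{K/\Q}\alpha|^{1/[K:\Q]}>1$. The geometric mean of the absolute values of the conjugates is $\mu^h$ for $\beta$, and it is $\mu^{[L:\Q]\dim V/2}$ for $\beta'$. The lemma follows.
\end{proof}

\begin{notation}\label{limits}
Fix a prime $p$, a sequence $(A_m)$ in $\mathcal A$, and a nonprincipal ultrafilter on $\mathbb N$. Limits and the words ``almost all'' refer to this ultrafilter. Choose bases of the Tate modules, giving representations $\varrho_m\colon G_K\to\GL_n(\Z_p)$ with images $G_m$. Put
\[
G_\infty=\{\lim g_m: g_m\in G_m\},\qquad\varrho_\infty(\gamma)=\lim\varrho_m(\gamma)\in G_\infty.
\]
For each $j$, the groups $G_m$ and $G_\infty$ have the same image modulo $p^j$ for almost all $m$.

The homomorphism $\varrho_\infty$ need not be continuous. But a decomposition group has only finitely many continuous homomorphisms to $\GL_n(\Z/p^j)$. On such a group we therefore have $\varrho_\infty\equiv\varrho_m\pmod{p^j}$ for almost all $m$, and $\varrho_\infty$ is continuous there.

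Extend each embedding $\tau\colon K\to C$ to $\overline K$. This singles out a decomposition group, and gives Sen operators $\Theta_{m,\tau},\Theta_{\infty,\tau}\in M_n(C)$. Proposition \ref{Sen}(1), applied over a finite extension on which $\varrho_\infty$ is trivial modulo $p^a$, shows that $\Theta_{\infty,\tau}=\lim\Theta_{m,\tau}$. In particular $\Theta_{\infty,\tau}$ is idempotent. It lies in the $C$-span of $G_\infty$.
\end{notation}

\begin{lemma}\label{weight limit}
Every $G_\infty$-subquotient $V$ of $\overline\Q_p^{\,n}$ satisfies
\[
\sum_\tau\tr(\Theta_{\infty,\tau}\mid V\otimes_{\overline\Q_p}C)=\tfrac12[K:\Q]\dim V.
\]
\end{lemma}

\begin{proof}
Put $\delta=(\det V)^M$ and $\psi=\delta\circ\varrho_\infty$. These characters take values in the units of a finite extension of $\Q_p$. We first show that $\psi$ is continuous and unramified outside $p$.

Fix $j$. Modulo $p^j$, the character $\delta$ factors through the reduction of $G_\infty$ modulo some power of $p$. So for almost all $m$ it defines, through $\varrho_m$, a continuous character $\psi_m$ of $G_K$ modulo $p^j$. Suppose that almost all $\psi_m$ ramify outside $p$. Choose inertia elements $\gamma_m$ at places not above $p$ with $\psi_m(\gamma_m)\neq1$. The matrices $\varrho_m(\gamma_m)^M$ are unipotent, and so is their limit. Hence $\delta(\lim\varrho_m(\gamma_m))=1$, a contradiction. There are only finitely many characters unramified outside $p$ with values in a given finite group. So almost all $\psi_m$ are equal, and they equal $\psi$ modulo $p^j$. This proves the claim.

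The character $\psi$ is Hodge--Tate, with weight $k_\tau=M\tr(\Theta_{\infty,\tau}\mid V\otimes C)$ at $\tau$. It is therefore attached to an algebraic Hecke character, by \cite[Chapter III]{Ser68}. This Hecke character is pure of weight $2\sum_\tau k_\tau/[K:\Q]$. The weight can be read from Frobenius at any finite place, using crystalline Frobenius at places above $p$. We must show that it equals $M\dim V$.

Choose a finite extension $F/K_v$ over which almost all $A_m$ have good reduction, with the same Weil polynomial $\mathcal W$. This is possible because the completions of the fields $K_{A_m}$ above $v$, and the Weil polynomials over them, range over finite sets. If $v\nmid p$, then $\varrho_\infty(\mathrm{Frob}_F)$ has characteristic polynomial $\mathcal W$.

Suppose that $v\mid p$. A finite $G_F$-module has only finitely many finite flat models over $\cO_F$, as they lie between a minimal and a maximal one \cite[\S2.2]{Ray}. So for each $j$, almost all $A_m$ give the same model of $\varrho_\infty|_{G_F}$ modulo $p^j$. These models form a $p$-divisible group with Tate module $\varrho_\infty|_{G_F}$. Modulo $p^j$, the Dieudonn\'e module of its special fibre is that of almost all $A_m$. Thus $\varrho_\infty|_{G_F}$ is crystalline, and the linearized Frobenius of the Dieudonn\'e module has characteristic polynomial $\mathcal W$.

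In both cases the Frobenius eigenvalue attached to $\psi|_{G_F}$ is a product of $M\dim V$ roots of $\mathcal W$. Each root has weight $1$, which finishes the proof.
\end{proof}

\section{Applications}\label{applications}

We remain in Situation \ref{global situation}.

\begin{notation}\label{J}
For $A\in\mathcal A$, let $N_p\subset G_K$ be the intersection of the kernels of the $\rho_\ell$ with $\ell\neq p$. If $A$ has potentially good reduction at all places above $p$, put $N_p'=N_p$. Otherwise let $N_p'$ be the intersection of the kernels of the $\rho_\ell$ with $\ell\nmid p(p-1)$. Put $J_p=\rho_p(N_p)$ and $J_p'=\rho_p(N_p')$. These are closed normal subgroups of $\rho_p(G_K)$.

Let $w\mid p$ be a place of a number field containing $K_A$. For $\ell\neq p$, the inertia group $I_w$ acts on $T_\ell A$ through a pro-$\ell$ group, and trivially in the case of good reduction. So $N_p$ contains the wild inertia group $P_w$. Likewise $N_p'$ contains every element of $I_w$ whose supernatural order involves only primes dividing $p-1$.
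\end{notation}

\begin{proposition}\label{fixed p}
For every prime $p$ there is an $m\geq1$ such that $1+p^m\Z_p\subset J_p$ for all $A\in\mathcal A$.
\end{proposition}

\begin{proof}
In this proof, ``bounded'' means bounded in terms of $p$, $g$ and $K$. Let $A\in\mathcal A$. The group $J_p\cap(1+p^2M_n(\Z_p))$ is a torsion-free pro-$p$ group of rank at most $n^2$. It therefore has a characteristic uniform subgroup $H$ of bounded index, by \cite[Theorems 3.10 and 4.5]{DDMS}. Put $\fh=p^2\log H$. This is a $\Z_p$-Lie algebra normalized by $\rho_p(G_K)$, with $[\fh,\fh]\subset p^2\fh$. The group $\exp(p^a\fh)$ is normal in $\rho_p(G_K)$ and has bounded index in $J_p$.

Let $w\mid p$ be a place of $K$. The inertia group of $K_A(A[p^2])$ above $w$ has pro-$p$ image under $\rho_p$. This image is thus the image of wild inertia, and lies in $J_p$. Consequently $I'=I_w\cap\rho_p^{-1}(\exp(p^a\fh))$ has bounded index in $I_w$. It is also normal in $G_{K_w}$. Together with a Frobenius lift it topologically generates an open subgroup $G_F$, where $I_F=I'$ and $[F:K_w]$ is bounded. There are finitely many such fields $F$. By Proposition \ref{Sen}(2), there is a $c_0$ independent of $A$ such that all Sen operators of $T_pA$ lie in $p^{-c_0}\fh_{\cO_C}$.

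Suppose now that the proposition fails. Choose $A_m\in\mathcal A$ whose group $J_p$ does not contain $1+p^m\Z_p$. Let $\fh_m$ be the corresponding Lie algebras, and use Notation \ref{limits}. The ultrapower of $C$ is an algebraically closed field. The classes of bounded sequences form a proper valuation subring $R$ of it. Constant sequences embed $C$ in $R$ and in its residue field $\kappa$.

Choose $n^2$ generators of each $\fh_m$, and let $\Lambda\subset M_n(R)$ be the $R$-span of the resulting $n^2$ sequences. This is a Lie algebra, normalized by the image $\Gamma$ of $\prod_mG_m$. Since $p$ is invertible in $R$, the idempotents $\theta_\tau=(\Theta_{m,\tau})_m$ lie in $\Lambda$.

Over $\kappa$, the group $\Gamma$ reduces to $G_\infty$, and $\theta_\tau$ reduces to $\Theta_{\infty,\tau}$. The composition factors of $\kappa^n$ under $G_\infty$ come from $\overline\Q_p$ by extension of scalars. So Lemma \ref{weight limit} gives condition (2) of Proposition \ref{scalars}, with $\lambda=[K:\Q]/2$. We conclude that $1\in\Lambda$. This means that, for some $c_1\geq2$, the scalar $p^{c_1}$ lies in $\fh_m$ for almost all $m$. For these $m$ we have $1+p^{c_1}\Z_p\subset J_p$, contrary to the choice of $A_m$.
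\end{proof}

\begin{proposition}\label{large p}
There are integers $p_0,c_2\geq 1$, depending only on $g$, $K$ and $v$, such that for all $A\in\mathcal A$ and all $p>p_0$:
\begin{enumerate}
\item $1+p\Z_p\subset J_p$; and
\item $x^{c_2}\in J_p'$ for every $x\in\mu_{p-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Take $L=K_A$ and $d=M[K:\Q]$. By \cite[Theorem B]{GSK}, the set $\mathfrak j=\log(J_p\cap(1+pM_n(\Z_p)))$ is a $\Z_p$-module. We apply Proposition \ref{scalars} with
\[
R=\cO_C,\qquad\Lambda=p^{-1}\mathfrak j_R,\qquad\Gamma=\rho_p(G_L).
\]
For the $\theta_i$ we take the elements $\theta_{w,j}$, adding zeros to make their number $d$. They lie in $\Lambda$ by Proposition \ref{large local}(2), because $P_w\subset N_p$. The two conditions hold by Proposition \ref{large local}(1) and Lemma \ref{weight large}, with $\lambda=[L:\Q]/2$. So the scalar $p$ lies in $\mathfrak j$, as required.

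(2) Let $\overline\Gamma$ be the image of $G_{K_A}$ on the semisimplification of $A[p]$. It has no nontrivial normal $p$-subgroup. By Larsen--Pink \cite[Theorem 0.2]{LP}, it has normal subgroups $Z\subset\Gamma_1$ such that $[\overline\Gamma:\Gamma_1]$ is bounded in terms of $n$, the group $Z$ is abelian of order prime to $p$, and $\Gamma_1/Z$ is a product of nonabelian simple groups.

The group $\Gamma_1$ permutes the eigenspaces of $Z$ over $k$. So the centralizer $\Gamma_2$ of $Z$ in $\Gamma_1$ is a normal subgroup of index at most $n!$. The quotient $\Gamma_2/Z$ is again a product of nonabelian simple groups, and its normal subgroups are perfect. Let $L/K_A$ be the extension corresponding to $\Gamma_2$. The integer $d_0=[L:\Q]/2$ is bounded independently of $A$ and $p$. The image $\Delta$ of $N_p'\cap G_L$ is normal in $\Gamma_2$, hence
\[
\Delta=[\Delta,\Delta]\cdot(\Delta\cap Z).
\]

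For each place $w\mid p$ of $L$, lift $\rec_w(x)^{-1}$ to an element of $I_w$ whose order involves only primes dividing $p-1$. The product $\gamma$ of these lifts lies in $N_p'\cap G_L$. Let $V$ be a composition factor of $A[p]\otimes k$ under $G_L$. By Proposition \ref{large local}(3) and Lemma \ref{weight large}, we have $\det(\gamma\mid V)=\bar x^{\,d_0\dim V}$.

Write the image of $\gamma$ in $\Delta$ as $\gamma'z$, with $\gamma'\in[\Delta,\Delta]$ and $z\in\Delta\cap Z$. Then $z$ acts on $V$ by a scalar, and has the same determinant as $\gamma$. So $z^{n!}$ acts on every $V$ by $\bar x^{\,d_0n!}$. Choose $\sigma\in N_p'\cap G_L$ lifting $z^{n!}$. The matrix $x^{-d_0n!}\rho_p(\sigma)$ is unipotent modulo $p$, so $\rho_p(\sigma)^{p^m}$ converges to $x^{d_0n!}$ as $m\to\infty$. Hence $x^{d_0n!}\in J_p'$. Take for $c_2$ a common multiple of the possible values of $d_0n!$.
\end{proof}

We can now prove a precise form of Theorem \ref{intro main}.

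\begin{theorem}\label{main}
There is an integer $c=c(g,K,v)\geq1$ with the following property. For every $A\in\mathcal A$, every prime $p$ and every $x\in\Z_p^\times$, there is a $\sigma\in G_K$ with
\[
\rho_p(\sigma)=x^c\qquad\text{and}\qquad\rho_\ell(\sigma)=1\ \text{ for all }\ell\nmid p(p-1).
\]
If $x\equiv1\pmod p$, or if $A$ has potentially good reduction at all places above $p$, then we can arrange that $\rho_\ell(\sigma)=1$ for all $\ell\neq p$.

For abelian varieties with potentially good reduction at all places above a prime $q$, the same holds with $c$ depending only on $g$, $[K:\Q]$ and $q$.
\end{theorem}

\begin{proof}
Let $c$ be a multiple of $c_2$ and of the orders of the groups $(\Z/p^m)^\times$, where $p\leq p_0$ and $m$ is given by Proposition \ref{fixed p}. For $p\leq p_0$ we get $x^c\in J_p$. For $p>p_0$, use $\Z_p^\times=\mu_{p-1}\times(1+p\Z_p)$ and Proposition \ref{large p}.

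For the last assertion, let $B$ be the Weil restriction of $A$ to $\Q$. It has dimension $g[K:\Q]$. It has potentially good reduction at a prime exactly when $A$ has potentially good reduction at all places above that prime. The module $T_\ell B$ is induced from $T_\ell A$. An element of $G_\Q$ which acts on $T_pB$ by a scalar preserves the summand $T_pA$, and so lies in $G_K$. Thus the constant $c(g[K:\Q],\Q,q)$ works for $A$.
\end{proof}

Part (1) of Theorem \ref{intro main} is contained in this statement. For part (2), let $x\in\Z_p^\times$. Either $x^b\equiv1\pmod p$, or $A$ has potentially good reduction above $p$. So $\rho(G_K)$ contains the element equal to $x^{cb}$ at $p$ and to $1$ elsewhere. Since $\rho(G_K)$ is closed, part (2) follows.

We end with two consequences. Their constants depend only on $c$ and, in the first, on $\varepsilon$.

\begin{corollary}\label{orbits}
Let $A\in\mathcal A$, and let $Q\in A(\overline K)$ have order $N$. If $N$ has $\nu$ distinct prime factors, then
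\[
[K(Q):K]\geq\frac{|(\Z/N)^\times|}{2c^{\nu}}.
\]
In particular, for every $\varepsilon>0$ and every finite extension $L/K$, the exponent of $A(L)_{\mathrm{tors}}$ is $O_{c,\varepsilon}([L:K]^{1+\varepsilon})$ and its order is $O_{c,g,\varepsilon}([L:K]^{2g+\varepsilon})$.
\end{corollary}

\begin{proof}
Write $Q=Q_1+\dots+Q_\nu$, where $Q_i$ has order $p_i^{m_i}$ and $p_1>\dots>p_\nu$. No prime greater than $p_i$ divides $p_i(p_i-1)$. By Theorem \ref{main}, the stabilizer of $Q_1,\dots,Q_{i-1}$ can therefore send $Q_i$ to $x^cQ_i$ for any unit $x$. The $c$-th powers have index at most $c$ in $(\Z/p^m)^\times$ for odd $p$, and at most $2c$ for $p=2$. Multiplying the sizes of these orbits gives the inequality. Its right side is at least a positive constant times $N^{1-\varepsilon}$, which gives the last sentence.
\end{proof}

\begin{corollary}
There is an integer $t\geq1$ which kills $H^1(\Gal(K(A[p^m])/K),A[p^m])$ for all $A\in\mathcal A$ and all prime powers $p^m$. If a point $Q\in A(K)$ is divisible by $N$ in all but finitely many completions of $K$, then $tQ\in NA(K)$.
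\end{corollary}

\begin{proof}
A central element acts trivially on group cohomology, so this $H^1$ is killed by $x^c-1$ for every $x\in\Z_p^\times$. These elements generate a nonzero ideal $p^{t_p}\Z_p$, and $t_p=0$ unless $p-1$ divides $c$. Take $t=\prod_pp^{t_p}$. If $p^m\mid N$, then the Kummer class of $Q$ in $H^1(K,A[p^m])$ vanishes over $K(A[p^m])$ by Chebotarev's theorem. It is therefore killed by $t$.
\end{proof}

\end{document}
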